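\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hh}{\mathbf h}
\newcommand{\B}{\mathsf B}
\newcommand{\Sp}{\mathsf S}
\newcommand{\N}{\mathsf N}
\newcommand{\bms}{m^{\operatorname{BMS}}}

\title[Effective counting in automorphism orbits]{Effective counting of points of bounded height in automorphism orbits on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a K3 surface over $\Qb$ with non-elementary automorphism group, and let $\delta$ be the critical exponent of this group. We show that an infinite orbit of algebraic points contains $cT^{\delta}+O(T^{\delta-\eta})$ points of logarithmic height at most $T$, with $c,\eta>0$, unless infinitely many of its points lie on one $(-2)$-curve or one singular elliptic fibre. This solves the counting problem studied by Silverman and Baragar for all such orbits. The theorem extends to geometrically finite groups acting on any surface of irregularity zero. We also show that blowing up a K3 or Enriques surface at algebraic points outside its $(-2)$-curves gives a surface with finitely generated automorphism group.
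\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective surface over $\Qb$ with $H^1(X,\mathcal O_X)=0$, for instance a K3, Enriques or rational surface. Fix an ample divisor $A$ and a logarithmic Weil height $h_A$. For a finitely generated group $\Gamma<\Aut(X)$ and a point $p\in X(\Qb)$, we study
\[
N_T(\Gamma,p):=\#\{q\in\Gamma p:\ h_A(q)\le T\}.
\]
The orbit is defined over one number field, so this number is finite by Northcott's theorem.

By the Hodge index theorem, $\Gamma$ acts on a hyperbolic space of dimension $\rho(X)-1$, where $\rho(X)$ is the Picard number. We call $\Gamma$ \emph{geometrically finite} if this action has finite kernel and geometrically finite image, and we denote its critical exponent by $\delta$. The full automorphism group of a K3 or Enriques surface is geometrically finite, as a consequence of the cone theorems of Sterk and Namikawa (\cite{Ste}, \cite{Nam}; see \cite{Kik}).

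Silverman \cite{Sil} found the asymptotic of $N_T(\Gamma,p)$ for a family of K3 surfaces on which $\Gamma$ is virtually cyclic. The problem for non-elementary groups was taken up by Baragar, who obtained bounds for surfaces in $(\mathbb P^1)^3$ \cite{Ba96}. For one class of K3 surfaces, he later proved that the exponent of growth of an infinite orbit is the dimension of the limit set \cite{Ba11}.

The analogous problem for \emph{curves}, ordered by degree, concerns a linear orbit. Dolgachev \cite{Dol} observed that it is covered by the counting theorems for Kleinian groups. Heights of points, however, transform linearly only up to an error, and this error can be as large as the main term. In general no choice of height functions removes it (\cite{BvL}, \cite{Kaw}, \cite{CD}). Filip and Tosatti \cite{FT} constructed a nonlinear substitute, namely a canonical height on the boundary of the ample cone of a K3 surface without $(-2)$-curves. To our knowledge, neither an asymptotic formula nor the exponent of growth of $N_T(\Gamma,p)$ has been established in general.

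We prove an asymptotic formula with a power saving. As usual when counting rational points, certain curves have to be set aside.

\begin{defn}
An irreducible curve $C\subset X$ is \emph{special} if $C^2<0$, or if $C$ is a rational curve in a fibre of a genus one fibration preserved by a parabolic element of $\Gamma$. A point $p\in X(\Qb)$ is \emph{regular} if each special curve contains only finitely many points of $\Gamma p$.
\end{defn}

In particular, a point lying on no special curve is regular.

\begin{thm}\label{main}
Let $\Gamma<\Aut(X)$ be non-elementary and geometrically finite. There exists $\eta>0$ such that for every regular point $p$ with infinite orbit, as $T\to\infty$,
\[
N_T(\Gamma,p)=c\,T^{\delta}+O(T^{\delta-\eta}),
\]
where $c>0$ depends on $\Gamma$, $A$ and the orbit of $p$.
\end{thm}

When the stabilizer of $p$ is trivial, $c$ is given by integrating the power $-\delta$ of a boundary canonical height against the Patterson--Sullivan measure (Theorem \ref{count}).

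\subsection*{Orbits on K3 surfaces}
If a K3 surface has no $(-2)$-curve, its automorphism group acts as a lattice by the Torelli theorem, so $\delta=\rho(X)-2$.

\begin{cor}
Let $X$ be a K3 surface over $\Qb$ with $\rho(X)\ge3$ and no $(-2)$-curve. Suppose that $p$ has infinite orbit and lies on no singular fibre of a genus one fibration. Then there are $c,\eta>0$ with
\[
N_T(\Aut(X),p)=c\,T^{\rho(X)-2}+O(T^{\rho(X)-2-\eta}).
\]
\end{cor}

For smooth surfaces of degree $(2,2,2)$ in $(\mathbb P^1)^3$ with Picard number three, the count is thus $cT+O(T^{1-\eta})$. On every K3 surface with non-elementary automorphism group, the regular points with infinite orbit are Zariski dense (Proposition \ref{many}). We do not give an asymptotic for the other points, whose orbits can grow faster (Remark \ref{sharp}).

\subsection*{Heights, degrees and stabilizers}
The main arithmetic step compares the height of a point with the degree of the smallest automorphism that reaches it.

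\begin{thm}\label{compare}
Let $\Gamma$ be as in Theorem \ref{main} and let $p$ be regular. Then, uniformly in $q\in\Gamma p$,
\[
\max\{1,h_A(q)\}\asymp\min\{A\cdot g_*A:\ g\in\Gamma,\ gp=q\}.
\]
\end{thm}

Dinh and Oguiso \cite{DO} constructed a blow-up of a K3 surface whose automorphism group is not finitely generated. Its centres lie over $(-2)$-curves. Our proof of Theorem \ref{compare} gives a result in the opposite direction.

\begin{cor}\label{fg}
Let $X$ be a K3 or Enriques surface over $\Qb$, and let $p_1,\dots,p_l\in X(\Qb)$ be distinct points lying on no $(-2)$-curve. The blow-up of $X$ at these points has a finitely generated automorphism group.
\end{cor}

\subsection*{On the proof of Theorem \ref{main}}
We follow the scheme that Pan \cite{Pan}, building on \cite{OS} and \cite{MO}, used to count the circles in an ideal triangle by hyperbolic area. The problem is rewritten as a count of group elements with a bound that depends on their direction. The cusps are cut off at a small power of $T$ and estimated separately. The rest is counted by thickening and exponential mixing.

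In \cite{Pan} the dependence on the direction is explicit. Here it is governed by the ratio $h_A(g^{-1}p)/(A\cdot g_*A)$, for which there is no formula. We bound this ratio from above by a telescoping argument like that of Filip and Tosatti \cite{FT}. The new points are a lower bound modulo the stabilizer of $p$, obtained from Zariski decomposition and Northcott's theorem, and an effective count that allows this stabilizer to be infinite.

\section{Preliminaries}

\subsection{Notations}
Let $V=\operatorname{Pic}(X)\otimes\mathbb R$. Its intersection form has signature $(1,n)$, and $\Gamma$ acts on it by push-forward. Put $o=A/\sqrt{A^2}$ and
\begin{align*}
\mathbb H^n&=\{x:x^2=1,\ x\cdot o>0\},& \N&=\{x:x^2=0,\ x\cdot o>0\},\\
\B&=\{x:x^2\ge0,\ x\cdot o=1\},& \Sp&=\B\cap\N.
\end{align*}
We use the Euclidean norm $|v|^2=2(v\cdot o)^2-v^2$. It satisfies
\begin{equation}\label{chord}
|x-y|^2\le 2\,x\cdot y\qquad(x,y\in\B).
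\end{equation}
For $g\in\Gamma$, set
\[
\|g\|:=o\cdot go=\cosh d(o,go),\qquad \hat g:=go/\|g\|\in\B.
\]
Then $\|g^{-1}\|=\|g\|$, $\|gg'\|\le2\|g\|\|g'\|$ and $|gv|\le2\|g\||v|$.

From now on $\Gamma$ is non-elementary and geometrically finite. It is finitely generated \cite{Bow}, hence residually finite \cite{BL}. So it has a normal subgroup of finite index which acts faithfully on $V$, and in which no element has an eigenvalue that is a root of unity other than $1$. A $\Gamma$-orbit is a finite union of orbits of this subgroup, and regularity passes to the subgroup. It therefore suffices to prove our results for the subgroup, and \emph{we replace $\Gamma$ by it}.

\subsection{Cusps and genus one fibrations}
Let $E_1,\dots,E_r\in\N$ represent the orbits of parabolic fixed points, and let $P_i$ be the stabilizer of $E_i$. The rays $\mathbb R_+E_i$ are rational. By our choice of $\Gamma$, the group $P_i\simeq\mathbb Z^{k_i}$ is unipotent. If $\ell$ denotes word length in $P_i$, then
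\begin{equation}\label{unip}
\|u\|\asymp1+\ell(u)^2,\qquad |uv|\ll(1+\ell(u))|v|\qquad(u\in P_i,\ v\in E_i^{\perp}).
\end{equation}

\begin{thm}[\cite{Giz}, \cite{CF}; see also \cite{CD}]\label{giz}
A parabolic automorphism of a smooth projective surface in characteristic zero preserves a genus one fibration, whose fibre class spans its fixed isotropic line. Unless the surface is abelian, the induced automorphism of the base has finite order.
\end{thm}

We may thus take $E_i$ to be the fibre class of a genus one fibration $\pi_i:X\to\mathbb P^1$. The group $P_i$ acts on the base through a finite group. Averaging the standard height of $\mathbb P^1$ over that group gives a Weil height $h_{E_i}$ for $E_i$ which is $P_i$-invariant and constant on fibres.

\begin{lem}\label{chain}
There are a finite set $S_0\subset\Gamma$ and $C_1\ge1$ with the following property. Every $g\in\Gamma$ is a product $s_1\cdots s_m$ of elements of $S_0\cup P_1\cup\dots\cup P_r$ whose partial products $g_j=s_1\cdots s_j$ satisfy
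\[
\|g_{j-1}\|\,\|s_j\|\,\|g_j^{-1}g\|\le C_1\|g\|\quad\text{for all }j,\qquad \sum_j\|g_{j-1}\|\,\|s_j\|\le C_1\|g\|.
\]
\end{lem}

\begin{proof}
Let $\mathcal C$ be a closed metric neighbourhood of the convex hull of the limit set, large enough to contain $o$. By geometric finiteness \cite{Bow}, there is an invariant family of open horoballs at the parabolic points such that $\Gamma$ acts cocompactly on their complement in $\mathcal C$. We may assume that they avoid $o$ and are at distance at least $1$ from each other. If $H_i$ is the horoball at $E_i$, then $P_i$ acts cocompactly on $\mathcal C\cap\partial H_i$.

On the segment $[o,go]\subset\mathcal C$, mark the endpoints, the points where it enters or leaves a horoball, and the points outside the horoballs at integer distance from $o$. Each marked point is within bounded distance of $\Gamma o$. Two consecutive marked points are either at distance at most $1$, or are the entry and exit points of one horoball $bH_i$. In the latter case, choose the two nearby orbit points in $bP_io$.

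This gives $e=g_0,g_1,\dots,g_m=g$, with each $g_{j-1}^{-1}g_j$ in a fixed finite set or in some $P_i$. The point $g_jo$ is within bounded distance of the point at time $t_j$ on the segment. The $t_j$ are non-decreasing, and a unit interval contains boundedly many of them. Hence $\|g_{j-1}\|\|s_j\|\asymp e^{t_j}$ and $\|g_j^{-1}g\|\asymp e^{-t_j}\|g\|$. Both inequalities follow.
\end{proof}

We write
\[
a\prec g\quad\text{if}\quad\|a\|\,\|a^{-1}g\|\le2C_1\|g\|.
\]
The partial products in Lemma \ref{chain} satisfy $g_j\prec g$.

\subsection{Measures and effective equidistribution}
Let $\mu$ be the Patterson--Sullivan probability measure on $\Sp$ seen from $o$. The measure $dm(rx)=\delta r^{\delta-1}dr\,d\mu(x)$ on $\N$ is $\Gamma$-invariant. Identify $T^1\mathbb H^n$ with
\[
Z=\{(\xi,\zeta)\in\N^2:\xi\cdot\zeta=1\},
\]
where the base point is $(\xi+\zeta)/\sqrt2$ and the geodesic flow is $a_t(\xi,\zeta)=(e^t\xi,e^{-t}\zeta)$. The Bowen--Margulis--Sullivan measure is given by
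\[
\int f\,d\bms=\iint f\Big(\xi,\frac{y}{\xi\cdot y}\Big)(\xi\cdot y)^{-\delta}\,d\mu(y)\,dm(\xi).
\]
It is invariant under $\Gamma$, under $a_t$, and under $(\xi,\zeta)\mapsto(\zeta,\xi)$.

We recall the following from \cite{Su79} and \cite{Su84}. The mass $|\bms|$ of $\Gamma\backslash Z$ is finite. The support of $\mu$ is the limit set, and $\mu$-almost every point is conical. We have $\delta>k_i/2$ for all $i$, and
\begin{equation}\label{upper}
\#\{g\in\Gamma:\|g\|\le T\}\ll T^{\delta}.
\end{equation}

\begin{thm}[\cite{Sto} without cusps, \cite{LP} with cusps]\label{mix}
There is $0<\eta_0<\min\{1,\delta\}$ such that for $f_1,f_2\in C^1_c(\Gamma\backslash Z)$ and $t>0$,
\[
\int f_1\cdot(f_2\circ a_t)\,d\bms=\frac{\bms(f_1)\,\bms(f_2)}{|\bms|}+O(\|f_1\|_{C^1}\|f_2\|_{C^1}e^{-\eta_0t}).
\]
\end{thm}

The next statement is an effective form of a theorem of Roblin \cite{Rob}. Under a spectral gap hypothesis it is contained in \cite{MO}. We need it for every $\delta>0$, so we include the thickening argument. Here $\|\varphi\|_{\operatorname{Lip}}$ is the supremum norm plus the Lipschitz constant.

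\begin{prop}\label{sector}
Let $\eta_1=\eta_0/5$. For every Lipschitz function $\varphi\ge0$ on $\B$ and every $T\ge1$,
\[
\sum_{\|g\|\le T}\varphi(\hat g)=\frac{\mu(\varphi)}{|\bms|}\,T^{\delta}+O(\|\varphi\|_{\operatorname{Lip}}T^{\delta-\eta_1}).
\]
\end{prop}

\begin{proof}
We may assume that $\varphi$ is $C^1$ and $\|\varphi\|_{\operatorname{Lip}}=1$. For $g\ne e$, let $g^{\pm}\in\Sp$ be the endpoint of the ray from $o$ through $g^{\pm1}o$. Since $|\hat g-g^+|\ll\|g\|^{-2}$, we may replace $\hat g$ by $g^+$, by \eqref{upper}. The Cartan decomposition gives
\begin{equation}\label{rankone}
g^{\pm1}v=\|g\|\,(v\cdot g^{\mp})\,g^{\pm}+O(|v|).
\end{equation}

As $\mu$ is not a point mass, there is a non-negative $\theta\in C_c^\infty(Z)$ with
\[
\int\theta\Big(\xi,\frac y{\xi\cdot y}\Big)(\xi\cdot y)^{-\delta}d\mu(y)=1\qquad\text{whenever }e^{-1}\le\xi\cdot o\le e.
\]
For $0<\epsilon\le1$, let $\beta\ge0$ be a smooth function supported in $[e^{-\epsilon},e^{\epsilon}]$, with $\int\beta(r)\,dr/r=1$ and $\|\beta\|_{C^1}\ll\epsilon^{-2}$. For $x\in\Sp$, put $\Phi_1(rx)=\varphi(x)\beta(r)$ and $\Phi_2(rx)=\beta(r)$. Define
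\[
f_1(\xi,\zeta)=\Phi_1(\xi)\theta(\xi,\zeta),\qquad f_2(\xi,\zeta)=\Phi_2(\zeta)\theta(\zeta,\xi).
\]
Their integrals are $\delta\mu(\varphi)+O(\epsilon)$ and $\delta+O(\epsilon)$.

Let $L=e^t$ be large. Unfold the correlation of the $\Gamma$-averages of $f_1$ and $f_2$, and substitute $g\xi/L$ for $\xi$ in the term indexed by $g$. The correlation becomes
\[
L^{-\delta}\sum_{\|g\|\asymp L}\iint f_1\Big(\frac{g\xi}L,\frac yJ\Big)f_2\Big(\xi,\frac{g^{-1}y}{LJ}\Big)J^{-\delta}\,d\mu(y)\,dm(\xi),\qquad J=\frac{g\xi\cdot y}{L}.
\]
The integrand vanishes unless $J\asymp1$ and $|\xi|\asymp1$. Put $s=\|g\|/L$. By \eqref{rankone}, we may replace $g\xi/L$ by $s(\xi\cdot g^-)g^+$ and $g^{-1}y/L$ by $s(y\cdot g^+)g^-$, changing each integral by $O(\epsilon^{-4}/L)$.

The second argument of $f_2$ is then $g^-/(\xi\cdot g^-)$, which does not involve $y$. So integration in $y$ produces $\Phi_1(s(\xi\cdot g^-)g^+)$. Now write $\xi=rx/(x\cdot g^-)$ with $x\in\Sp$ and integrate in $x$. The double integral equals
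\[
\delta\int\Phi_1(srg^+)\Phi_2(g^-/r)\frac{dr}r=\delta\,\varphi(g^+)K(s),\qquad K(s):=\int\beta(sr)\beta(1/r)\frac{dr}r.
\]
Theorem \ref{mix} and \eqref{upper} now give
\[
\sum_g\varphi(g^+)K(\|g\|/L)=\delta L^\delta\Big(\frac{\mu(\varphi)}{|\bms|}+O(\epsilon+\epsilon^{-4}L^{-\eta_0})\Big).
\]
The function $K\ge0$ is supported in $[e^{-2\epsilon},e^{2\epsilon}]$ and satisfies $\int K(s)\,ds/s=1$. Integrating against $dL/L$ from a large constant to $Te^{\pm2\epsilon}$ therefore bounds the required sum from above and from below, up to $O(1)$. Take $\epsilon=T^{-\eta_1}$.
\end{proof}

\section{Heights along an orbit}

\subsection{Vector heights}
We use the standard properties of heights, as in \cite[Part B]{HS}. Following Baragar, choose Weil heights for a basis of $V$ and collect them in a map $\hh:X(\Qb)\to V$ such that
\[
\hh(q)\cdot D=h_D(q)+O_D(1)\qquad\text{for every divisor }D.
\]
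This is possible because numerically trivial line bundles on $X$ are torsion. Functoriality of heights says that $\hh(gq)=g\hh(q)+O_g(1)$.

Let $h=h_A/\sqrt{A^2}+\text{const}$, with the constant chosen so that $h\ge1$. It suffices to prove our theorems with $h$ in place of $h_A$. We have $h(q)=\hh(q)\cdot o+O(1)$, and $|\hh(q)|\ll h(q)$ because $A$ is ample.

\begin{prop}[cf. \cite{FT}]\label{lin}
Uniformly in $g\in\Gamma$ and $q\in X(\Qb)$,
\[
\hh(gq)=g\hh(q)+O(\|g\|).
\]
In particular, there is $C_0$, independent of $g$ and $q$, such that
\begin{equation}\label{basic}
\Big|\frac{h(g^{-1}q)}{\|g\|}-\hh(q)\cdot\hat g\Big|\le C_0.
\end{equation}
\end{prop}

\begin{proof}
First let $g=u\in P_i$. A bounded change of $\hh$ does not affect the claim, so we may assume that $\hh\cdot E_i=h_{E_i}$. For a generator $s$ of $P_i$, the vector $\hh(sq)-s\hh(q)$ is then bounded and orthogonal to $E_i$. Write $u$ as a word of length $\ell(u)$. Then $\hh(uq)-u\hh(q)$ is a sum of $\ell(u)$ such vectors, each moved by an element of length at most $\ell(u)$. By \eqref{unip}, the sum is $O(\|u\|)$.

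The claim thus holds on $S_0\cup P_1\cup\dots\cup P_r$. For general $g$, apply Lemma \ref{chain} and put $q_j=g_j^{-1}gq$. Then
\[
\hh(gq)-g\hh(q)=\sum_jg_{j-1}\big(\hh(s_jq_j)-s_j\hh(q_j)\big),
\]
and this has norm $\ll\sum_j\|g_{j-1}\|\|s_j\|\ll\|g\|$. For \eqref{basic}, apply the estimate to $g^{-1}$ and intersect with $o$.
\end{proof}

\subsection{A lower bound for heights}
Fix a regular point $p$, with stabilizer $\Gamma_p$. Implied constants may now depend on $p$. Set
\[
F(g):=h(g^{-1}p),\qquad\psi(g):=\frac{F(g)}{\|g\|},\qquad \Delta(g):=\min_{\lambda\in\Gamma_p}\|\lambda g\|.
\]
Both $F$ and $\Delta$ are functions on $\Gamma_p\backslash\Gamma$. By Northcott's theorem,
\begin{equation}\label{north}
F(g)\to\infty\quad\text{as}\quad\Delta(g)\to\infty.
\end{equation}
The next two lemmas use regularity only for curves of negative self-intersection.

\begin{lem}\label{pos}
Let $\mathcal K\subset V$ be a compact set of nef classes of positive square. There are $c,C>0$ such that
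\[
\hh(q)\cdot x\ge c\,h(q)-C\qquad(q\in\Gamma p,\ x\in\mathcal K).
\]
\end{lem}

\begin{proof}
Since $|\hh|\ll h$, such a bound for one class $x$ gives a uniform bound near $x$. So it is enough to treat a single $x$.

Choose a rational class $y$ close to $x-\epsilon o$, with $\epsilon$ small. Then $y^2>0$, $y\cdot o>0$, and $x-y$ is ample. The class $y$ is big. By Zariski decomposition, it is the sum of a nef class and an effective $\mathbb Q$-divisor $R$ whose components have negative square. Hence $x=A'+R$ with $A'$ ample.

We have $\hh\cdot A'\ge ch-O(1)$ everywhere, and $\hh\cdot R\ge-O(1)$ outside the support of $R$. That support contains only finitely many points of $\Gamma p$.
\end{proof}

\begin{lem}\label{convex}
If $a\prec g$, then
\[
F(a)\ll1+\frac{F(g)}{\|a^{-1}g\|}.
\]
\end{lem}

\begin{proof}
Put $q=a^{-1}p$ and
\[
x=\frac{a^{-1}o}{\|a\|}+\frac{a^{-1}go}{\|a^{-1}g\|}.
\]
This class is ample, $x\cdot o=2$, and
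\[
x^2\ge\frac{2\|g\|}{\|a\|\|a^{-1}g\|}\ge\frac1{C_1}.
\]
So $x$ lies in a fixed compact set of nef classes of positive square. Lemma \ref{pos} gives $\hh(q)\cdot x\ge cF(a)-C$. On the other hand, apply \eqref{basic} to the point $q$ and the two elements $a^{-1}$ and $a^{-1}g$. This gives
\[
\hh(q)\cdot x\le\frac{h(p)}{\|a\|}+\frac{F(g)}{\|a^{-1}g\|}+2C_0.\qedhere
\]
\end{proof}

\begin{lem}\label{NT}
Let $q\in\Gamma p$, and let $P_{i,q}$ be its stabilizer in $P_i$. Then
\[
h(u^{-1}q)\gg_q\min_{v\in P_{i,q}}\|vu\|\qquad(u\in P_i).
\]
\end{lem}

\begin{proof}
Let $C$ be an irreducible component through $q$ of a fibre of $\pi_i$. A subgroup $P'$ of finite index in $P_i$ preserves $C$. Multiplying $u$ by a fixed element changes both sides by bounded factors, so we may assume that $u\in P'$.

If $C$ is special, then $P'q$ is finite and the right side is bounded. Otherwise the fibre is irreducible and $C$ is a smooth curve of genus one. Take $q$ as its origin, and shrink $P'$ so that it acts by translations. Then $u\mapsto u^{-1}q$ embeds $P'/(P'\cap P_{i,q})$ in $C(\Qb)$.

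On $C$, the function $h$ is comparable to $1$ plus the N\'eron--Tate height. The latter is a positive definite quadratic form on the real span of any finitely generated subgroup. Hence $h(u^{-1}q)\gg_q1+\min_{v\in P_{i,q}}\ell(vu)^2$, and \eqref{unip} completes the proof.
\end{proof}

Theorem \ref{compare} is a restatement of the following proposition.

\begin{prop}\label{coer}
There are constants $0<c_1\le1\le c_2$ such that
\[
c_1\Delta(g)\le F(g)\le c_2\Delta(g)\qquad(g\in\Gamma).
\]
\end{prop}

\begin{proof}
We may assume that $\Delta(g)=\|g\|$. The upper bound follows from \eqref{basic}, so we must show that $\psi(g)\gg1$.

Let $a\prec g$ and $\lambda\in\Gamma_p$. Then
\[
\|g\|\le\|\lambda g\|\le2\|\lambda a\|\|a^{-1}g\|\le4C_1\|\lambda a\|\,\|g\|/\|a\|,
\]
so that
\begin{equation}\label{inherit}
\Delta(a)\ge\|a\|/(4C_1).
\end{equation}
By \eqref{north}, there is therefore $K>1$, independent of $g$, such that the term $1$ in Lemma \ref{convex} can be absorbed into the left side once $\|a\|\ge K$. Since $\|a^{-1}g\|\ge\|g\|/(2\|a\|)$, we obtain
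\begin{equation}\label{persist}
\psi(g)\gg\psi(a)\qquad\text{if }a\prec g\text{ and }\|a\|\ge K.
\end{equation}

If $\|g\|<K$, then $\psi(g)\ge1/K$. Otherwise, let $a=g_j$ be the first partial product in Lemma \ref{chain} with $\|a\|\ge K$. Then $a=bs_j$, where $b=g_{j-1}$ lies in the finite set $\{\|b\|<K\}$. By \eqref{persist}, it suffices to show that $\psi(a)\gg1$.

If $s_j\in S_0$, then $a$ lies in a fixed finite set and we are done. Suppose that $s_j=u\in P_i$, and put $q=b^{-1}p$. There are finitely many possible $q$, and $bP_{i,q}b^{-1}\subset\Gamma_p$. By Lemma \ref{NT} and \eqref{inherit},
\[
F(a)=h(u^{-1}q)\gg\min_{v\in P_{i,q}}\|bvu\|\ge\Delta(a)\gg\|a\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{fg}]
By uniqueness of the minimal model, the automorphism group of the blow-up is the stabilizer of $\{p_1,\dots,p_l\}$ in $\Aut(X)$. If $\Aut(X)$ is elementary, all its subgroups are finitely generated. Otherwise, take $\Gamma$ of finite index in $\Aut(X)$. It suffices to show that the stabilizer $\Gamma_{\mathbf p}$ of the tuple $\mathbf p=(p_1,\dots,p_l)$ is finitely generated.

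Factor $\lambda\in\Gamma_{\mathbf p}$ by Lemma \ref{chain}. The orbits of $p_1,\dots,p_l$ avoid all negative curves, so Lemma \ref{convex} applies to each of these points with $g=\lambda$. It shows that the tuples $\mathbf q_j=g_j^{-1}\mathbf p$ have bounded height. Hence they lie in a finite set $Q\subset\Gamma\mathbf p$ that does not depend on $\lambda$.

For $\mathbf q\in Q$, fix $t_{\mathbf q}\in\Gamma$ with $t_{\mathbf q}\mathbf q=\mathbf p$, taking $t_{\mathbf p}=e$. Then $\lambda$ is the product of the elements $t_{\mathbf q_{j-1}}s_jt_{\mathbf q_j}^{-1}\in\Gamma_{\mathbf p}$. Finitely many such elements have $s_j\in S_0$. For fixed $\mathbf q,\mathbf q'\in Q$, the set of $s\in P_i$ with $s\mathbf q'=\mathbf q$ is empty or a coset of a subgroup of $\mathbb Z^{k_i}$. So all the factors lie in one finitely generated subgroup of $\Gamma_{\mathbf p}$.
\end{proof}

\subsection{On the regularity hypothesis}
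This subsection is not used in the proof of Theorem \ref{main}. The assumption of the next proposition holds when $X$ is a K3 surface and $\Gamma$ has finite index in $\Aut(X)$ \cite{Ste}.

\begin{prop}\label{many}
Suppose that the negative curves form finitely many $\Gamma$-orbits. Let $D$ be an irreducible curve with ample class. Then every $p\in D(\Qb)$ of sufficiently large height is regular and has infinite orbit.
\end{prop}

\begin{proof}
In this proof the constants do not depend on $p$. On any irreducible curve $C$, heights are asymptotically proportional to degrees. That is,
\begin{equation}\label{curve}
\hh(q)/h(q)\to C/(C\cdot o)\qquad\text{as }h(q)\to\infty,\ q\in C.
\end{equation}
So for $p\in D$ of large height, $\hh(p)\cdot x\gg h(p)$ for all $x\in\B$. Proposition \ref{lin} gives $h(gp)\gg h(p)\|g\|$, and the orbit is infinite.

The same proposition shows that $\hh(gp)/h(gp)$ is within $O(1/h(p))$ of the cone $\{x^2\ge0\}$. Fix representatives for the orbits of negative curves. By \eqref{curve}, if $h(p)$ is large, each of them contains only finitely many points of $\Gamma p$.

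Finally, let $g\in\Gamma$. The ray from $go$ to $E_i$ enters $H_i$ within bounded distance of $P_io$. Hence $\|ug\|\ll go\cdot E_i$ for some $u\in P_i$, and
\[
h_{E_i}(gp)=h_{E_i}(ugp)=\hh(p)\cdot g^{-1}E_i+O(go\cdot E_i)\gg h(p).
\]
As $h_{E_i}$ is bounded on the singular fibres of $\pi_i$, the orbit avoids them.
\end{proof}

\begin{rem}\label{sharp}
Let $\Gamma$ act as a non-uniform lattice on $\mathbb H^2$, so that $\delta=1$. Suppose that $p$ has finite stabilizer and lies on a rational fibre preserved by a parabolic element $u$. Then $u$ acts on the normalization of the fibre by a M\"obius map, so $h(u^jp)\ll j$ for $j\ge1$. By Proposition \ref{lin}, $h(gu^jp)\ll j\|g\|$. There are $\gg Y$ cosets $g\langle u\rangle$ with a representative of norm at most $Y$. Summing over $j$ gives $N_T(\Gamma,p)\gg T\log T$.
\end{rem}

\section{Effective counting for regular orbits}

In this section $p$ is regular and $\Gamma p$ is infinite. We write
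\[
N(T):=\#\{q\in\Gamma p:h(q)\le T\}.
\]

\subsection{Reformulation as a weighted count on the group}
Let $c_1,c_2$ be as in Proposition \ref{coer}, so that $0<\psi\le c_2$. Fix a Lipschitz function $\chi:\mathbb R\to[0,1]$ which vanishes on $(-\infty,c_1/2]$ and equals $1$ on $[c_1,\infty)$. Define
\[
w(g):=\frac{\chi(\psi(g))}{\sum_{\lambda\in\Gamma_p}\chi(\psi(\lambda^{-1}g))}.
\]
The denominator has finitely many non-zero terms, and it is at least $1$ by Proposition \ref{coer}. The weights $w$ sum to $1$ on each coset $\Gamma_pg$. Therefore
\begin{equation}\label{reform}
N(T)=\sum_{g:\ \|g\|\psi(g)\le T}w(g),
\end{equation}
and only elements with $\|g\|\le2T/c_1$ contribute. We also note that
\begin{equation}\label{cocycle}
\psi(\lambda^{-1}g)=\frac{\psi(g)}{\lambda o\cdot\hat g}\qquad(\lambda\in\Gamma_p).
\end{equation}

\subsection{Number of elements with a long cusp excursion}

\begin{defn}
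For $Y>1$, an element $g\in\Gamma$ is \emph{$Y$-good} if there is $a\prec g$ with $Y\le\|a\|\le Y^2$.
\end{defn}

Fix $0<\kappa<1$ with $\kappa<\delta-k_i/2$ for all $i$.

\begin{lem}\label{bad}
For all large $Y$ and all $T\ge1$,
\[
\#\{g:\|g\|\le T,\ g\text{ is not }Y\text{-good}\}\ll T^{\delta}Y^{-\kappa}+Y^{\delta}.
\]
\end{lem}

\begin{proof}
By \eqref{upper}, we may assume that $\|g\|\ge Y$. Let $g_j$ be the first partial product in Lemma \ref{chain} with $\|g_j\|\ge Y$. If $g$ is not $Y$-good, then $\|g_j\|>Y^2$, so $\|s_j\|>Y/2$. For large $Y$ this forces $s_j$ to lie in some $P_i$. Thus $g=bub'$ with
\[
\|b\|<Y,\qquad u\in P_i,\qquad \|u\|>Y/2,\qquad\|b\|\|u\|\|b'\|\le C_1T.
\]
By \eqref{upper} and \eqref{unip}, the number of such triples is
\[
\ll T^\delta\sum_{\|b\|<Y}\|b\|^{-\delta}\sum_i\sum_{\substack{u\in P_i\\ \|u\|>Y/2}}\|u\|^{-\delta}\ll T^\delta(\log Y)\sum_iY^{k_i/2-\delta}.\qedhere
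\]
\end{proof}

\subsection{Regularity of $\psi$ and $w$}
For $a\in\Gamma$, put $v_a=a\hh(a^{-1}p)$. By Proposition \ref{lin}, $|v_a|\ll\|a\|$. Applying \eqref{basic} to the point $a^{-1}p$ and the element $a^{-1}g$, we get
\begin{equation}\label{local}
|\psi(g)-v_a\cdot\hat g|\le C_0\,(ao\cdot\hat g)\qquad(a,g\in\Gamma).
\end{equation}

\begin{lem}\label{holder}
There is $C_2$ such that for every $Y$-good $g$ and every $g'\in\Gamma$,
\[
|\psi(g)-\psi(g')|\le C_2\big(Y^{-1}+Y^2|\hat g-\hat g'|\big).
\]
\end{lem}

\begin{proof}
Take $a\prec g$ with $Y\le\|a\|\le Y^2$. Then
\[
ao\cdot\hat g=\|a^{-1}g\|/\|g\|\ll Y^{-1},\qquad ao\cdot\hat g'\ll Y^{-1}+Y^2|\hat g-\hat g'|.
\]
Now apply \eqref{local} to $g$ and to $g'$, and use $|v_a|\ll Y^2$.
\end{proof}

\begin{lem}\label{mult}
There is $C_3$ such that the following holds for large $Y$. If $g$ is $Y$-good, $\lambda\in\Gamma_p$, and both $\psi(g)$ and $\psi(\lambda^{-1}g)$ are at least $c_1/2$, then $\|\lambda\|\le C_3Y^4$.
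\end{lem}

\begin{proof}
By \eqref{cocycle}, $\lambda o\cdot\hat g\ll1$. So $|\hat\lambda-\hat g|\ll\|\lambda\|^{-1/2}$ by \eqref{chord}. Moreover $\psi(\lambda)=h(p)/\|\lambda\|$. Lemma \ref{holder} with $g'=\lambda$ gives
\[
c_1/2\le\psi(g)\ll\|\lambda\|^{-1}+Y^{-1}+Y^2\|\lambda\|^{-1/2}.\qedhere
\]
\end{proof}

If $\xi\in\Sp$ is a conical limit point, then $\inf_{a\in\Gamma}ao\cdot\xi=0$. So \eqref{local} shows that the limit
\[
\hat h_p(\xi):=\lim_{\hat g\to\xi}\psi(g)
\]
exists. In the setting of \cite{FT}, this is the canonical height of $p$ for the class $\xi$.

\subsection{Conclusion}
The following theorem implies Theorem \ref{main}.

\begin{thm}\label{count}
There is $\eta>0$, independent of $p$, and there is $c>0$ such that
\[
N(T)=c\,T^\delta+O(T^{\delta-\eta}).
\]
If $\Gamma_p$ is trivial, then
\[
c=\frac1{|\bms|}\int\hat h_p(\xi)^{-\delta}\,d\mu(\xi).
\]
\end{thm}

\begin{proof}
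\textbf{Step 1: Approximation by Lipschitz functions.}
Let $Y$ be large and put $B=4\delta+13$. For $t\in[0,c_2]$ and $x\in\B$, set
\[
\Omega(t,x)=\chi(t)\Big/\max\Big\{1,\sum_{\lambda\in\Gamma_p,\ \|\lambda\|\le C_3Y^4}\chi\Big(\frac t{\lambda o\cdot x}\Big)\Big\}.
\]
The sum has $O(Y^{4\delta})$ terms, and $\lambda o\cdot x\ge1/(2\|\lambda\|)$. So $\Omega$ has Lipschitz constant $O(Y^{B-1})$. By \eqref{cocycle} and Lemma \ref{mult},
\begin{equation}\label{wOm}
w(g)=\Omega(\psi(g),\hat g)\qquad\text{if $g$ is $Y$-good}.
\end{equation}

Let $\mathcal G$ be the set of elements that are both $Y$-good and $Y^B$-good. Define, for $x\in\B$,
\[
\varphi(x)=\min\Big\{c_2,\ \inf_{g\in\mathcal G}\big(\psi(g)+C_2Y^{2B}|x-\hat g|\big)\Big\},\qquad W(x)=\Omega(\varphi(x),x).
\]
Then $\|\varphi\|_{\operatorname{Lip}}\ll Y^{2B}$ and $\|W\|_{\operatorname{Lip}}\ll Y^{3B}$. Also $0\le W\le1$, and $c_1/2\le\varphi\le c_2$ on the support of $W$. Lemma \ref{holder}, with $Y^B$ in place of $Y$, and \eqref{wOm} give
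\[
|\varphi(\hat g)-\psi(g)|\ll Y^{-B},\qquad|W(\hat g)-w(g)|\ll Y^{-1}\qquad(g\in\mathcal G).
\]
Put
\[
S(T)=\sum_{g:\ \|g\|\varphi(\hat g)\le T}W(\hat g).
\]
This sum, like \eqref{reform}, involves only elements with $\|g\|\ll T$. Using \eqref{upper} on $\mathcal G$ and Lemma \ref{bad} on its complement, we obtain
\begin{equation}\label{sandwich}
S(T-CT/Y)-\mathcal E\le N(T)\le S(T+CT/Y)+\mathcal E,
\end{equation}
where $C$ is a constant and $\mathcal E\ll T^\delta Y^{-\kappa}+Y^{B\delta}$.

\textbf{Step 2: The asymptotic formula.}
For $j\in\mathbb Z$, let
\[
W_j=W\cdot\max\{0,1-|Y\varphi-j|\}.
\]
Then $W=\sum_jW_j$ and $\|W_j\|_{\operatorname{Lip}}\ll Y^{3B}$. Only indices $j\asymp Y$ contribute, and $|\varphi-j/Y|\le1/Y$ on the support of $W_j$. Apply Proposition \ref{sector} to each $W_j$, with the two bounds $TY/(j\pm1)$ in place of $T$. Summing over $j$ gives
\begin{equation}\label{ST}
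S(T)=c_YT^\delta+O\big(T^\delta Y^{-1}+Y^{3B+1}T^{\delta-\eta_1}\big),
\end{equation}
where $c_Y=|\bms|^{-1}\int W\varphi^{-\delta}d\mu\ll1$.

Let $B'=\max\{3B+1,B\delta\}$. By \eqref{sandwich} and \eqref{ST}, for all large $Y$ and $T$,
\begin{equation}\label{final}
\big|T^{-\delta}N(T)-c_Y\big|\ll Y^{-\kappa}+Y^{B'}T^{-\eta_1}.
\end{equation}
Let $T\to\infty$ and then $Y\to\infty$. We see that $c=\lim T^{-\delta}N(T)$ exists and that $c_Y=c+O(Y^{-\kappa})$. Taking $Y=T^{\eta_1/(B'+\kappa)}$ in \eqref{final} proves the formula with $\eta=\kappa\eta_1/(B'+\kappa)$.

\textbf{Step 3: Positivity of $c$.}
Let $\xi,\xi'\in\Sp$ be distinct limit points. They are limits of ample classes, so $\xi+\xi'$ is nef and has positive square. The orbit is infinite, so $h$ is unbounded on it. By Lemma \ref{pos}, after possibly exchanging $\xi$ and $\xi'$, some $q\in\Gamma p$ satisfies $\hh(q)\cdot\xi\ge C_0+2$.

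Since $N(T)$ depends only on the orbit, we may assume that $q=p$. By \eqref{basic}, there is a neighbourhood $U$ of $\xi$ in $\B$ such that $\psi(g)\ge1\ge c_1$ whenever $\hat g\in U$.

As $\xi$ lies in the support of $\mu$, Proposition \ref{sector} provides $\gg T^\delta$ elements with $\hat g\in U$ and $\|g\|\le T/c_2$. Fix $Y$ large. By Lemma \ref{bad}, at least half of these elements are $Y$-good when $T$ is large. Each of them contributes $w(g)\gg Y^{-4\delta}$ to \eqref{reform}, by \eqref{wOm}. Hence $N(T)\gg T^\delta$ and $c>0$.

\textbf{Step 4: The value of $c$.}
Suppose that $\Gamma_p$ is trivial. Then $w=1$ and $c_1\le\psi\le c_2$. For $M\ge1$, let $\varphi_M^-$ and $\varphi_M^+$ be the functions
\[
\inf_g\big(\psi(g)+M|x-\hat g|\big)\qquad\text{and}\qquad\sup_g\big(\psi(g)-M|x-\hat g|\big),
\]
truncated to take values in $[c_1,c_2]$. They are Lipschitz, and $\varphi_M^-(\hat g)\le\psi(g)\le\varphi_M^+(\hat g)$ for all $g$. The argument for \eqref{ST}, with $W=1$, gives
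\[
\int(\varphi_M^+)^{-\delta}d\mu\le c\,|\bms|\le\int(\varphi_M^-)^{-\delta}d\mu.
\]
As $M\to\infty$, both $\varphi_M^+$ and $\varphi_M^-$ converge to $\hat h_p$ at every conical limit point. The formula for $c$ follows by dominated convergence.
\end{proof}

\end{document}
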